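\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[bookmarks=false]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ol}{\overline}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\nc}[1]{\langle\!\langle #1 \rangle\!\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Pro-$\ell$ covers of affine curves with rational cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

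\begin{abstract}
Let $U$ be any affine hyperbolic curve in characteristic zero, and let $\ell$ be any prime. We show that, over a single finite extension $K$ of the ground field, $U$ has an infinite tower of geometrically connected Galois \'etale covers of $\ell$-power degree in which every point above a cusp is $K$-rational. For three-point covers with prescribed $\ell$-power bounds on the ramification indices, such a tower exists over some number field exactly when the bounds form a hyperbolic triple. The reason is that the image of the Galois group grows at a smaller exponential rate than the fundamental group on which it acts.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A single Galois cover of a curve over $\ol{\Q}$ can be defined over a number field, together with its automorphisms and the points of a given fiber. As one climbs a tower of covers, this field usually grows. We are interested in towers along which it stays fixed.

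Let $U$ be a smooth, geometrically connected curve over a field $k$ of characteristic zero, with smooth completion $X$. The points of $X\setminus U$ are the \emph{cusps}. A \emph{base point} is either a point of $U(k)$ or a \emph{tangential base point}, that is, a $k$-rational cusp with a local parameter $t$. The fiber of a finite \'etale cover at a tangential base point is the set of lifts to the cover of the map
$$\Spec\, \bigcup_{e\geq1}\ol{k}((t^{1/e}))\to U.$$
The Galois group acts on it through the coefficients of the series (\cite[\S15]{De}).

Fix a prime $\ell$, a nonempty finite set $B$ of base points, and a finite extension $K/k$. We say that $B$ \emph{splits} in a cover of $U_K$ if $G_K$ acts trivially on the fiber at each $b\in B$. We write
$$\Pi_K(U,B)$$
for the Galois group of the compositum of all connected Galois \'etale covers of $U_K$ of $\ell$-power degree in which $B$ splits. These covers are geometrically connected, their automorphisms are defined over $K$, and all of their points above the points of $X$ underlying $B$ are $K$-rational.

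When $U$ is projective and $B$ is one point, $\Pi_K(U,B)$ is the maximal pro-$\ell$ quotient of the \emph{$K$-rational geometric fundamental group} of Frey, Kani and V\"olklein (\cite{FKV}), whose study goes back to Ihara. The basic problem is to decide when such a group is infinite.

\subsection{Main results}
Abelian covers never give an infinite group. In our setting, the finiteness theorem of Katz and Lang reads as follows.

\begin{theorem}[\cite{KL}]\label{Tkl}
If $k$ is finitely generated over $\Q$, then every open subgroup of $\Pi_K(U,B)$ has finite abelianization.
\end{theorem}

Indeed, such an abelianization is a quotient, with trivial Galois action, of the first $\ell$-adic homology group of a curve. On that group a Frobenius element has no eigenvalue of absolute value $1$.

Whether nonabelian covers can do better over a number field was decided only recently. Keller and Pagano used the method of Golod and Shafarevich to prove:

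\begin{theorem}[\cite{KP}]\label{Tkp}
There is a pointed projective curve over a number field $K$ whose $K$-rational geometric fundamental group is infinite.
\end{theorem}

See also the related work of Chenal \cite{Ch} on arithmetic surfaces. Theorem \ref{Tkp} is an existence statement. It raises the problem of what happens for a curve given in advance, and in the first place for
$$T=\PP^1\setminus\{0,1,\infty\}.$$
We solve this problem for all affine curves, with base points at the cusps and allowing a finite extension of the ground field. An affine curve of genus $g$ with $n$ cusps is \emph{hyperbolic} if $2g-2+n>0$. The other affine curves have abelian geometric fundamental group, so Theorem \ref{Tkl} rules them out.

\begin{theorem}\label{Tmain}
Let $U$ be an affine hyperbolic curve over a field $k$ of characteristic zero, with $k$-rational cusps. Let $B$ consist of one tangential base point at each cusp, and let $\ell$ be a prime. Then there is a finite extension $K/k$ such that $\Pi_K(U,B)$ is infinite, and indeed is not $\ell$-adic analytic.
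\end{theorem}

For three-point covers we can also prescribe the ramification. Let $u$ be the coordinate on $T$, and let $B_T$ consist of the tangential base points with parameters $u$, $1-u$ and $1/u$. Let $e=(e_0,e_1,e_\infty)$, where each $e_i$ is a power of $\ell$ or is $\infty$. Write $\Pi_K(e)$ for the quotient of $\Pi_K(T,B_T)$ classifying covers whose ramification index above $i$ divides $e_i$.

\begin{theorem}\label{Tthree}
The group $\Pi_K(e)$ is infinite for some number field $K$ if and only if
$$\frac1{e_0}+\frac1{e_1}+\frac1{e_\infty}<1.$$
In that case $K$ can be chosen unramified at all primes other than $\ell$.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item If $k$ is finitely generated, the inertia groups in $\Pi_K(U,B)$ are finite, since the cyclotomic character acts trivially on them. So the towers in Theorem \ref{Tmain} are eventually \'etale towers of projective curves. The number of $K$-points of these curves grows at least linearly with the genus.
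\item The base points matter. For $x=6/41$, the group $\Pi_K(T,\{x\})$ is finite for every $\ell$ and every number field $K$. If $x$ is the golden ratio, then for every $\ell$ it is infinite for some $K$ (Proposition \ref{Pordinary}).
\item By enlarging $K$, the exponential growth rate of $\Pi_K(T,B_T)$ can be brought arbitrarily close to that of the free pro-$\ell$ group of rank two (Proposition \ref{Pcount}).
\item We do not make $K$ explicit, and we do not determine which pointed projective curves have the analogous property.
\end{enumerate}
\end{remark}

The group $\Pi_K(U,B)$ is the quotient of a free pro-$\ell$ group $\pi$ by a few relations for each generator of the image of $G_K$. Enlarging $K$ makes these relations deeper, but also more numerous. To compare the two effects, we filter the image of the Galois group by weight, as Ihara did in \cite{Ih}. We show that its graded pieces grow at a strictly smaller exponential rate than those of $\pi$. The Golod--Shafarevich inequality then applies to a sufficiently small open subgroup.

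For $T$, the growth estimate comes from Soul\'e's theorem, by an argument of Hain and Matsumoto (\cite{HM}). For a general curve, we let one cusp run into another and compare $U$ with a curve having one cusp fewer. That an additional puncture adds little to the Galois representation is a principle familiar from work on Oda's problem (\cite{NTU}, \cite{Ma96}, \cite{IN}). The idea of imposing infinitely many deep relations in order to force splitting appears, for number fields, in \cite{HMR}.

\subsection{Outline of the sections}
In \S\ref{Sback} we give a presentation of $\Pi_K(U,B)$ and set up the weight filtration. In \S\ref{Sgs} we prove the version of the Golod--Shafarevich inequality that we need, and we estimate the contribution of the Galois relations to it. The two growth estimates are in \S\ref{Sgrowth}. Theorems \ref{Tmain} and \ref{Tthree} are proved in \S\ref{Sproof}. Appendix \ref{Aordinary} treats ordinary base points of $T$, and Appendix \ref{Acount} counts three-point covers over a fixed field. Neither appendix is used in the main text.

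\subsection{Notation and conventions}
The absolute Galois group of $k$ is $G_k$, and $\chi$ is the $\ell$-adic cyclotomic character. Generation and presentations are meant in the topological sense. The closed lower central series of a pro-$\ell$ group $\pi$ is $\pi=\pi^{(1)}\supseteq\pi^{(2)}\supseteq\cdots$. For $0<t<1$ we put
$$[e]_t=1+t+\cdots+t^{e-1},\qquad [\infty]_t=\frac1{1-t}.$$

\section{Background material}\label{Sback}

\subsection{Split covers}\label{Ssplit}
Fix $b_1\in B$, and let $\pi$ be the maximal pro-$\ell$ quotient of $\pi_1(U_{\ol k},b_1)$. For $b\in B$, let $P_b$ be the right $\pi$-torsor of pro-$\ell$ paths from $b_1$ to $b$. The group $G_k$ acts continuously and compatibly on $\pi=P_{b_1}$ and on each $P_b$. Let $G^\infty$ be the kernel of its action on $\coprod_b P_b$.

Choose paths $p_b\in P_b$, with $p_{b_1}=1$, and define $f_b:G_k\to\pi$ by $\sigma(p_b)=p_bf_b(\sigma)$. Then
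$$f_b(\sigma\sigma')=f_b(\sigma)\,\sigma(f_b(\sigma')).$$
Let $x_1,\dots,x_d$ generate $\pi$. The \emph{relations attached to $\sigma$} are the elements
\begin{equation}\label{Erel}
x_i^{-1}\sigma(x_i)\quad(1\leq i\leq d),\qquad f_b(\sigma)\quad(b\in B).
\end{equation}

\begin{lemma}\label{Lpres}
Suppose that $G_K$ is generated by $G^\infty$ and a subset $\Sigma$. Then $\Pi_K(U,B)$ is the quotient of $\pi$ by the relations attached to the elements of $\Sigma$.
\end{lemma}

\begin{proof}
Each $b\in B$ gives a section of $\pi_1(U_K)\to G_K$, and $B$ splits in a Galois cover exactly when all these sections map trivially to its group. The section at $b_1$ writes $\pi_1(U_K)$ as a semidirect product, and the section at $b$ differs from it by the cocycle $f_b$. So $\Pi_K(U,B)$ is the quotient of $\pi$ by the relations attached to all $\sigma\in G_K$.

For any quotient map $\psi$ from $\pi$, the set of $\sigma$ such that $\psi\circ\sigma=\psi$ and $\psi(f_b(\sigma))=1$ for all $b$ is a closed subgroup containing $G^\infty$. Hence it is enough to use $\sigma\in\Sigma$.
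\end{proof}

\subsection{The weight filtration}\label{Sweight}
Assume that $k$ is finitely generated over $\Q$, and that $U$ has genus $g$ and $n\geq1$ cusps $c_1,\dots,c_n$, all $k$-rational. We do not assume here that $U$ is hyperbolic.

The group $\pi$ is free on generators $x_1,\dots,x_d$, where $d=2g+n-1$. We take these to be $2g$ standard handle generators, to which we give weight $w_i=1$, and generators of inertia groups at $c_2,\dots,c_n$, to which we give weight $w_i=2$. With $u_i=x_i-1$, we have
$$A:=\Z_\ell[[\pi]]=\Z_\ell\nc{u_1,\dots,u_d}.$$
Let $A_m$ be the ideal of series of weighted order at least $m$. Since $G_k$ takes an inertia generator to a conjugate of one of its powers, it preserves $A_m$. The ranks $a_m$ of the free modules $\gr^mA=A_m/A_{m+1}$ satisfy
\begin{equation}\label{Eam}
\sum_{m\geq0}a_m\tau^m=\frac1{1-2g\tau-(n-1)\tau^2}.
\end{equation}

Put $M=\bigoplus_{b\in B}\Z_\ell[[P_b]]$ and $M_j=\bigoplus_{b\in B}p_bA_j$. For $m\geq1$, define a closed normal subgroup of $G_k$ by
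$$G^m=G^m(U,B)=\{\sigma\in G_k \mid (\sigma-1)M_j\subseteq M_{j+m}\text{ for all }j\geq0\}.$$
Since $\sigma$ acts on $A$ by a ring automorphism, and on $M$ semilinearly,
\begin{equation}\label{Egen}
\sigma\in G^m\iff
\begin{cases}
\sigma(u_i)-u_i\in A_{m+w_i}&\text{for all } i,\\
f_b(\sigma)-1\in A_m&\text{for all } b.
\end{cases}
\end{equation}
The intersection of the $G^m$ is $G^\infty$.

Spread $X$ out over a scheme of finite type over $\Z[1/\ell]$, and take a Frobenius element at a closed point of good reduction. By Weil's theorem, this gives $\varphi\in G_k$ such that $\chi(\varphi)$ is an integer $q>1$ and the eigenvalues of $\varphi$ on the Tate module of the Jacobian of $X$ have complex absolute value $q^{1/2}$. The \emph{weight $m$ part} of a representation of $\varphi$ is the sum of its generalized eigenspaces for eigenvalues of absolute value $q^{m/2}$.

The module $\gr^1A$ is the Tate module just mentioned, and $\gr A$ is generated by $\gr^1A$ and copies of $\Z_\ell(1)$ in degree $2$. Also, $\gr M\cong(\gr A)^{|B|}$ as a $G_k$-module. Thus $\gr^mM$ has weight $m$.

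\begin{lemma}\label{Lfilt}
\begin{enumerate}[(i)]
\item The group $G^m/G^{m+1}$ is a free $\Z_\ell$-module. Its rank $\rho_m=\rho_m(U,B)$ satisfies
$$\rho_m\leq 2g\,a_{m+1}+(n-1)a_{m+2}+|B|\,a_m.$$
\item The group $G_k/G^N$ is an $\ell$-adic Lie group. For $1\leq m<N$, the weight $m$ part of its Lie algebra, under the adjoint action, has dimension $\rho_m$.
\item The group $G^{2N}$ acts trivially on each $P_b/\pi^{(N)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{To (i):} The map $\sigma\mapsto\sigma-1$ embeds $G^m/G^{m+1}$ equivariantly into the endomorphisms of degree $m$ of $\gr M$. By (\ref{Egen}), it remains injective after evaluation on the $u_i$ and the $p_b$. This gives the bound, and it shows that $G^m/G^{m+1}$ has weight $m$.

\emph{To (ii):} By (\ref{Egen}), $G_k/G^N$ is a quotient of the image of $G_k$ in $\GL(M/M_{N+2})$. The group $G_k/G^1$ embeds in $\GL(\gr^1A)\times\GL(\gr^2A)$, so its Lie algebra has weight $0$. The other graded pieces were described in (i).

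\emph{To (iii):} A series of weighted order at least $2N$ has ordinary order at least $N$. By Magnus's theorem, an element of a free pro-$\ell$ group that is congruent to $1$ to order $N$ in $\Z_\ell\nc{u_1,\dots,u_d}$ lies in $\pi^{(N)}$. So the relations (\ref{Erel}) attached to any $\sigma\in G^{2N}$ lie in $\pi^{(N)}$.
\end{proof}

\section{A Golod--Shafarevich criterion}\label{Sgs}

\subsection{The inequality}
Let $x_1,\dots,x_s$ be free generators of a pro-$\ell$ group, with positive integer weights $w_i$. The \emph{degree} of an element $y$ is the weighted order of $y-1$ in $R=\F_\ell\nc{u_1,\dots,u_s}$, where $u_i=x_i-1$. Write $R_m$ for the ideal of series of weighted order at least $m$, so that $R_m=R$ for $m\leq0$.

The next lemma is the weighted form of the inequality of \cite{GS} (see \cite{Er}), adjusted for generators of finite order.

\begin{lemma}\label{Lgs}
Let $Q$ be the pro-$\ell$ group with generators $x_i$ and relations $x_i^{e_i}$ and $y_j$. Here $e_i>1$ is a power of $\ell$ or is $\infty$ (no relation), and $y_j$ has degree at least $d_j\geq1$. Let $\Lambda=\F_\ell[[Q]]$, and let $\Lambda_m$ be the image of $R_m$. Suppose that $0<\tau<1$ and
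\begin{equation}\label{Egs}
\sum_{i=1}^s\left(1-\frac1{[e_i]_{\tau^{w_i}}}\right)>1+\sum_j\tau^{d_j}.
\end{equation}
Then $\sum_m\dim(\Lambda/\Lambda_m)\,\tau^m=\infty$. In particular, $Q$ is infinite and is not $\ell$-adic analytic.
\end{lemma}

\begin{proof}
Put $\beta_m=\dim\Lambda/\Lambda_m$, and suppose that $H=\sum_m\beta_m\tau^m$ is finite.

The kernel of $R\to\Lambda$ is the closed two-sided ideal $J$ generated by the $u_i^{e_i}$ and the $y_j-1$. Modulo $JR_1$, these elements generate $J$ as a closed left ideal. Also, $R_m=\bigoplus_iR_{m-w_i}u_i$ for $m\geq1$. So for $m\geq1$ we have an exact sequence
$$\bigoplus_j\Lambda/\Lambda_{m-d_j}\to\bigoplus_i\Lambda/(\Lambda u_i^{e_i-1}+\Lambda_{m-w_i})\to\Lambda_1/\Lambda_m\to0,$$
where $u_i^{\infty}=0$. Take dimensions, multiply by $\tau^m$, and sum. We obtain
\begin{equation}\label{Ecount}
H\geq\sum_i\tau^{w_i}H_i-H\sum_j\tau^{d_j},\quad\text{where } H_i=\sum_m\dim\frac{\Lambda}{\Lambda u_i^{e_i-1}+\Lambda_m}\,\tau^m.
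\end{equation}

Fix $i$, and write $e=e_i$ and $t=\tau^{w_i}$. We claim that $tH_i\geq(1-1/[e]_t)H$. This is an equality if $e=\infty$. Otherwise, put
$$h_r=\sum_m\dim\frac{\Lambda u_i^r+\Lambda_m}{\Lambda u_i^{r+1}+\Lambda_m}\,\tau^m.$$
Right multiplication by $u_i$ maps the quotient indexed by $(r,m)$ onto the one indexed by $(r+1,m+w_i)$. Hence $h_{r+1}\leq th_r$. Since $H=h_0+\cdots+h_{e-1}$, it follows that $h_{e-1}\leq t^{e-1}H/[e]_t$. As $H_i=H-h_{e-1}$, the claim follows.

The claim and (\ref{Ecount}) contradict (\ref{Egs}), so $H=\infty$. Finally, $\Lambda_m$ contains $\Lambda_1^m$, and for an analytic pro-$\ell$ group $\dim\Lambda/\Lambda_1^m$ grows polynomially in $m$ (Lazard; see \cite[Chapters 11--12]{DDMS}).
\end{proof}

\subsection{The Galois relations}
We return to the setting of \S\ref{Sweight}.

\begin{prop}\label{Psmall}
Let $0<\tau<1$, and suppose that $\sum_m\rho_m(U,B)\tau^m<\infty$. Then for every $\eta>0$ there is a finite extension $K/k$, fixed by $G^\infty$, such that $\Pi_K(U,B)$ is the quotient of $\pi$ by relations $y_j$ with
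$$\sum_j\tau^{\deg y_j}<\eta.$$
\end{prop}

\begin{proof}
Choose $N\geq1$ such that $(d+|B|)\sum_{m\geq N}\rho_m\tau^m<\eta/2$. For each $m\geq N$, choose $\rho_m$ elements of $G^m$ lifting a basis of $G^m/G^{m+1}$. Together with $G^\infty$, all these elements generate $G^N$. By (\ref{Egen}), the relations attached to an element of $G^m$ have degree at least $m$. So the relations attached to the chosen elements contribute less than $\eta/2$.

The compact $\ell$-adic Lie group $G_k/G^N$ has an open uniform pro-$\ell$ subgroup. Let $\sigma_1,\dots,\sigma_h\in G_k$ lift generators of it. For each $a\geq0$, the elements $\sigma_i^{\ell^a}$ generate an open subgroup of $G_k/G^N$ (\cite[Theorem 3.6]{DDMS}).

Since $G^N/G^\infty$ is a pro-$\ell$ group, $\sigma_i^{\ell^a}$ tends to $1$ in $G_k/G^\infty$ as $a\to\infty$. So the relations attached to $\sigma_i^{\ell^a}$ tend to $1$ in $\pi$, and their degrees tend to infinity. The number of these relations does not depend on $a$. For large $a$, they therefore contribute less than $\eta/2$.

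Let $K$ be the fixed field of the open subgroup generated by $G^N$ and the $\sigma_i^{\ell^a}$, and apply Lemma \ref{Lpres}.
\end{proof}

\begin{remark}
If all the $e_i$ are infinite, (\ref{Egs}) requires $2g\tau+(n-1)\tau^2>1$. The bound in Lemma \ref{Lfilt} (i) gives the convergence of $\sum\rho_m\tau^m$ only when $2g\tau+(n-1)\tau^2<1$. Thus we need to improve that bound by an exponential factor, however small.
\end{remark}

\section{Growth of the Galois image}\label{Sgrowth}

\subsection{The line minus three points}
We use the following theorem (\cite{So}; for $\ell=2$, see also \cite{RW}).

\begin{theorem}[Soul\'e]\label{Tsoule}
Let $F$ be a number field with $s_1$ real and $s_2$ complex places. Let $G_{F,S}$ be the Galois group of its maximal extension unramified outside a finite set $S$ of places containing those above $\ell$ and $\infty$. Then $H^1(G_{F,S},\Q_\ell(j))$ has dimension $s_2$ for even $j\geq2$, and dimension $s_1+s_2$ for odd $j\geq3$.
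\end{theorem}

The next proposition is a consequence of the argument by which Hain and Matsumoto proved the generation part of the Deligne--Ihara conjecture (\cite{HM}). We give the proof, since Appendix \ref{Aordinary} uses additional base points.

\begin{prop}\label{Ptate}
Let $F$ be as above, and let $E\subset T(F)$ be a finite set, possibly empty. Let $r$ be the rank of the subgroup of $F^\times$ generated by the elements $x$ and $1-x$ for $x\in E$. If $0<t<1$ and
$$\alpha(t):=rt+\frac{s_2t^2}{1-t}+\frac{s_1t^3}{1-t^2}<1,$$
then $\sum_m\rho_m(T,B_T\cup E)\,t^{m/2}<\infty$, where the ground field is $F$.
\end{prop}

\begin{proof}
Here $\gr^mM=0$ for odd $m$, and $G_F$ acts on $\gr^{2j}M$ through $\chi^j$. So $G^1=\ker\chi$, the ranks $\rho_m$ vanish for odd $m$, and $G_F$ acts on $G^{2j}/G^{2j+1}$ through $\chi^j$.

By good reduction (\cite[XIII]{SGA1}, \cite[\S15]{De}), the action of $G_F$ on $M$ factors through $G_{F,S}$. For $S$ we may take the places above $\ell$ and $\infty$, together with those at which some $x$ or $1-x$ is not a unit.

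Fix $N\geq1$, and put $\Gamma=G_F/G^{2N+1}$ and $V=G^1/G^{2N+1}$. Then $V$ is a torsion-free nilpotent $\ell$-adic Lie group. Its Lie algebra $\nn$ is graded by the eigenspaces of $\varphi$, and the eigenspace $\nn_j$ for $q^j$ has dimension $\rho_{2j}$ when $1\leq j\leq N$. We have
$$V^{\mathrm{ab}}\otimes\Q_\ell=\nn/[\nn,\nn]\cong\bigoplus_{j=1}^N\Q_\ell(j)^{\nu_j}$$
for some integers $\nu_j$, as representations of the abelian group $\Gamma/V=\chi(G_F)$.

For $j\geq1$, all cohomology groups of $\chi(G_F)$ with coefficients in $\Q_\ell(j)$ vanish. By inflation and restriction,
$$\nu_j=\dim\Hom(V,\Q_\ell(j))^{\Gamma/V}=\dim H^1(\Gamma,\Q_\ell(j))\leq\dim H^1(G_{F,S},\Q_\ell(j)).$$
For $j\geq2$, Theorem \ref{Tsoule} identifies the right-hand side with the coefficient of $t^j$ in $\alpha(t)$.

For $j=1$ we argue directly. The abelian covers of $T_{\ol F}$ are generated by roots of $u$ and of $1-u$. Suppose $\sigma\in G^1$ fixes all $\ell$-power roots of $x$ and $1-x$ for $x\in E$. Then every $f_b(\sigma)$ lies in $\pi^{(2)}$. Choose the paths $p_b$ so that the generators of $\pi$ are obtained from the inertia generators at the tangential base points by transport along them. Then $\sigma$ conjugates each generator by one of the $f_b(\sigma)$, so $\sigma\in G^4$ by (\ref{Egen}). Kummer theory now gives $\nu_1=\rho_2\leq r$.

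The Lie algebra $\nn$ has a generating set with $\nu_j$ elements of degree $j$, and it is spanned by the left-normed brackets of words in these generators. Therefore
$$\sum_{j=1}^N\rho_{2j}t^j\leq\sum_{i\geq1}\alpha(t)^i,$$
and the right-hand side is finite and independent of $N$.
\end{proof}

\begin{corollary}\label{Ctripod}
Over any finitely generated field $k$ of characteristic zero, the series $\sum_m\rho_m(T,B_T)\tau^m$ converges for $0<\tau\leq\sqrt{3/4}$.
\end{corollary}

\begin{proof}
The action of $G_k$ factors through $G_{\Q}$, so we may take $k=\Q$. Then $\alpha(t)=t^3/(1-t^2)$, and $\alpha(3/4)=27/28$.
\end{proof}

\subsection{Filling in a cusp}
Keep the notation of \S\ref{Sweight}. Assume that $n\geq2$ and that $B=\{b_1,\dots,b_n\}$, where $b_i$ is a tangential base point at $c_i$. Put
$$C=U\cup\{c_n\},\qquad B'=\{b_1,\dots,b_{n-1}\},\qquad B_C=B'\cup\{c_n\},$$
where $c_n$ is regarded as an ordinary base point of $C$. Our aim is:

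\begin{prop}\label{Pfill}
For all $m\geq1$, we have $\rho_m(U,B)\leq\rho_m(C,B_C)+\rho_m(T,B_T)+1$.
\end{prop}

We first remove the base point $b_n$.

\begin{lemma}\label{Lforget}
For all $m\geq1$, we have $\rho_m(U,B)\leq\rho_m(U,B')+1$.
\end{lemma}

\begin{proof}
Let $x_d$ be the free generator belonging to $c_n$, and choose $p_{b_n}$ so that it transports $x_d$ to a generator of the inertia group at $b_n$. Write $f=f_{b_n}$. For $\sigma\in G^1$ we have $\chi(\sigma)=1$, and so $\sigma(x_d)=f(\sigma)^{-1}x_df(\sigma)$.

Suppose $\sigma\in G^m(U,B)\cap G^{m+1}(U,B')$, and let $\xi\in\gr^mA$ be the class of $f(\sigma)-1$. By (\ref{Egen}), $\xi$ determines $\sigma$ modulo $G^{m+1}(U,B)$. The class of $\sigma(u_d)-u_d$ in $\gr^{m+2}A$ is $u_d\xi-\xi u_d$, and it vanishes. A homogeneous element of a free associative algebra that commutes with the variable $u_d$ is a scalar multiple of a power of $u_d$. So the kernel of
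$$G^m(U,B)/G^{m+1}(U,B)\to G^m(U,B')/G^{m+1}(U,B')$$
has rank at most $1$.
\end{proof}

Now $U$ is the fiber at $c_n$ of the family $(C\times C)\setminus\Delta\to C$, where $\Delta$ is the diagonal. This family is the complement of a relative \'etale divisor in a smooth proper curve, and the elements of $B'$ are tangential base points on every fiber. The pro-$\ell$ fundamental groupoids of the fibers, based at $B'$, therefore form a local system on $C$ (\cite[XIII]{SGA1}, \cite[\S15]{De}).

We examine its fiber at $b_1$. Let $z$ be the local parameter defining $b_1$, and let $\Omega=\bigcup_e\ol k((\epsilon^{1/e}))$. The fiber is the groupoid of
$$U_\epsilon=C_\Omega\setminus\{c_\epsilon\},$$
where $c_\epsilon$ is the point near $c_1$ given by $z=\epsilon$. The group $G_k$ acts on this groupoid through the coefficients of $\Omega$.

\begin{lemma}\label{Llimit}
Let $\sigma\in G^{2N}(C,B')\cap G^{2N}(T,B_T)$. Then $\sigma$ acts trivially on the pro-$\ell$ fundamental groupoid of $(U_\epsilon,B')$ modulo the $N$th term of the lower central series.
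\end{lemma}

\begin{proof}
We use the van Kampen description of a degenerating curve (cf.\ \cite{IN}, \cite{Sa}). Blow up $X\times\Spec\ol k[[\epsilon]]$ at the point $c_1$ of the special fiber. The new special fiber consists of $X_{\ol k}$ and a projective line with coordinate $u=z/\epsilon$, meeting at $z=0$, $u=\infty$. The sections $c_1$ and $c_\epsilon$ pass through $u=0$ and $u=1$, and the other cusps specialize to $X_{\ol k}$. Removing the node and the sections from the two components leaves $C_{\ol k}$ and $T_{\ol k}$.

Let $Y$ be a finite \'etale cover of $U_\epsilon$. Base change the model to $\ol k[[\epsilon^{1/e}]]$, with $e$ sufficiently divisible, and normalize it in $Y$. The residue characteristic is zero. So, by Abhyankar's lemma and purity, the resulting cover is \'etale away from the node and the sections, and it is of Kummer type along them. Its special fiber restricts to \'etale covers $Y_C\to C_{\ol k}$ and $Y_T\to T_{\ol k}$.

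Write $Y(b)$ for the fiber at a tangential base point $b$. There are bijections
$$Y(b_i)\cong Y_C(b_i)\ \ (1<i<n),\qquad Y(b_1)\cong Y_T(0),\qquad Y_C(b_1)\cong Y_T(\infty).$$
The first two come from specialization along the sections; for the second we use $u^{1/e}=z^{1/e}\epsilon^{-1/e}$. In the third, both sides are the set of sections of the cover over $\ol k[[z^{1/e},u^{-1/e}]]$, where $\epsilon^{1/e}=z^{1/e}u^{-1/e}$. These bijections are functorial in $Y$. They are compatible with $G_k$, which fixes all the fractional powers of $z$, $u$ and $\epsilon$.

Add the fiber functor $Y\mapsto Y_C(b_1)$ as an extra object of the groupoid of $U_\epsilon$. We obtain $G_k$-equivariant morphisms into this groupoid from the groupoid of $(C,B')$ and from that of $T$, based at $0$ and $\infty$. If $Y$ is connected, then so is its special fiber, by Zariski's connectedness theorem. Hence the images of the two morphisms generate the groupoid of $U_\epsilon$.

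The same is then true of the pro-$\ell$ groupoids modulo the $N$th terms of their lower central series. By Lemma \ref{Lfilt} (iii), $\sigma$ acts trivially on both of the generating groupoids.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pfill}]
Let $N=m+3$. The modules $M/M_N$ attached to the fibers of our family, based at $B'$, form a lisse $\Z_\ell$-sheaf $\mathcal M$ on $C$.

The geometric monodromy of the family fixes the Tate module of the Jacobian of $X$, and it takes each inertia generator to a conjugate of itself. So it acts trivially on the graded pieces of $\mathcal M$. It therefore factors through $\pi_C/\pi_C^{(N)}$, where $\pi_C$ is the geometric pro-$\ell$ fundamental group of $C$. If $P$ is the torsor of pro-$\ell$ paths in $C$ from $b_1$ to $c_n$, parallel transport gives a $G_k$-equivariant surjection
$$P/\pi_C^{(N)}\times\mathcal M_{b_1}\to\mathcal M_{c_n}.$$

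Put $G'=G^{2N}(C,B_C)\cap G^{2N}(T,B_T)$. It acts trivially on the first factor by Lemma \ref{Lfilt} (iii), and on the second by Lemma \ref{Llimit}. So it acts trivially on $\mathcal M_{c_n}$, which is the module $M/M_N$ of $(U,B')$. By (\ref{Egen}), $G'\subseteq G^{m+1}(U,B')$.

Thus the Lie algebra of $G_k/G^{m+1}(U,B')$ is a quotient of the Lie algebra of $G_k/G'$. The latter embeds in the Lie algebra of
$$G_k/G^{2N}(C,B_C)\times G_k/G^{2N}(T,B_T).$$
Both maps commute with $\varphi$, and the same $\varphi$ serves for all three curves. Taking weight $m$ parts and applying Lemma \ref{Lfilt} (ii), we find
$$\rho_m(U,B')\leq\rho_m(C,B_C)+\rho_m(T,B_T).$$
We conclude by Lemma \ref{Lforget}.
\end{proof}

\section{Proofs of the main theorems}\label{Sproof}

In Theorem \ref{Tmain}, the pair $(U,B)$ descends to a finitely generated subfield $k_0$ of $k$. If $K_0/k_0$ is finite, then $\Pi_{kK_0}(U,B)$ surjects onto $\Pi_{K_0}(U,B)$. So we may assume that $k$ is finitely generated.

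\subsection{Curves with at least two cusps}\label{Stwo}
Suppose $n\geq2$, and let $\tau_0$ be the positive root of $2g\tau+(n-1)\tau^2=1$. Since $U$ is hyperbolic, $\tau_0^2\leq1/2$. We may therefore choose $\tau$ slightly larger than $\tau_0$ so that
$$2g\tau+(n-2)\tau^2<1<2g\tau+(n-1)\tau^2\qquad\text{and}\qquad\tau^2<\tfrac34.$$

The curve $C$ has $n-1$ cusps, so $\sum\rho_m(C,B_C)\tau^m$ converges by (\ref{Eam}) and Lemma \ref{Lfilt} (i). The series $\sum\rho_m(T,B_T)\tau^m$ converges by Corollary \ref{Ctripod}. Hence $\sum\rho_m(U,B)\tau^m$ converges, by Proposition \ref{Pfill}.

Apply Proposition \ref{Psmall} with $\eta=2g\tau+(n-1)\tau^2-1$. The resulting presentation of $\Pi_K(U,B)$ satisfies (\ref{Egs}), with all $e_i=\infty$. Lemma \ref{Lgs} gives Theorem \ref{Tmain} in this case.

\subsection{Curves with one cusp}
Suppose $n=1$, so that $g\geq1$. After a finite extension of $k$, there is a geometrically connected \'etale $\Z/\ell$-cover $X'\to X$ in which the cusp splits completely. Let $U'$ be the preimage of $U$, and let $\widetilde B$ consist of the $\ell$ tangential base points above $b_1$. By \S\ref{Stwo}, the group $\Pi_K(U',\widetilde B)$ is not analytic for some $K$.

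The set $\widetilde B$ is stable under $\Aut(U'/U)$. So the maximal pro-$\ell$ cover of $U'_K$ in which $\widetilde B$ splits is Galois over $U_K$. Its group over $U_K$ is a pro-$\ell$ group, and $B$ splits in it. Thus a quotient of $\Pi_K(U,B)$ contains $\Pi_K(U',\widetilde B)$ as an open subgroup. This completes the proof of Theorem \ref{Tmain}. \qed

\subsection{Three-point covers}
We now prove Theorem \ref{Tthree}. If $\sum1/e_i\geq1$, then the triangle group of type $e$ is virtually abelian, and so is $\Pi_K(e)$. By Theorem \ref{Tkl}, $\Pi_K(e)$ is finite.

Suppose that $\sum1/e_i<1$, and put $t=\tau^2=3/4$. We claim that
\begin{equation}\label{Etriple}
\sum_{i\in\{0,1,\infty\}}\frac1{1-t^{e_i}}<4.9.
\end{equation}
After reordering, $e$ is at least as large in each entry as one of
$$(2,4,8),\qquad(4,4,4),\qquad(3,3,9),\qquad(5,5,5).$$
The first two cover $\ell=2$, the third covers $\ell=3$, and the last covers $\ell\geq5$. For $a=2,3,4,5,8,9$, the number $1/(1-t^a)$ is less than
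$$2.29,\quad1.73,\quad1.47,\quad1.32,\quad1.12,\quad1.09,$$
respectively. This proves (\ref{Etriple}).

Since $1/[e_i]_t=(1-t)/(1-t^{e_i})$, it follows that
$$\sum_i\left(1-\frac1{[e_i]_t}\right)>3-\frac{4.9}4=1+t+\frac1{40}.$$
By Corollary \ref{Ctripod}, we can apply Proposition \ref{Psmall} over $\Q$ with $\eta=1/40$. We obtain a number field $K$ and relations $y_j$.

The group $\Pi_K(e)$ has three generators $\gamma_0,\gamma_1,\gamma_\infty$ of weight $2$. Its relations are the $\gamma_i^{e_i}$, the $y_j$, and the product $\gamma_0\gamma_1\gamma_\infty$, which has degree $2$. So (\ref{Egs}) holds, and $\Pi_K(e)$ is infinite.

Finally, $K$ is fixed by $G^\infty$. As noted in the proof of Proposition \ref{Ptate}, $G^\infty$ contains the inertia groups at all primes other than $\ell$. \qed

\appendix

\section{Ordinary base points}\label{Aordinary}

At an ordinary base point $x$ of $T$, the answer depends on the arithmetic of $x$. The mechanism in part (ii) below, a Galois image containing all inner automorphisms, was studied by Matsumoto (\cite{Ma11}).

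\begin{prop}\label{Pordinary}
\begin{enumerate}[(i)]
\item Suppose that $x\in\{-1,2,\frac12\}$, or that $x$ is a primitive sixth root of unity, or that $x$ and $1-x$ are both units in the ring of integers of $\Q(\sqrt5)$. Then $\Pi_K(T,B_T\cup\{x\})$ is infinite for some number field $K$.
\item Let $x\in T(\Q)$. Suppose there are primes $p,p'\neq\ell$ such that $v_p(x)$ and $v_{p'}(1-x)$ are positive and prime to $\ell$. Then $\Pi_K(T,\{x\})$ is finite for every number field $K$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{To (i):} Take $F=\Q(x)$ and $E=\{x\}$ in Proposition \ref{Ptate}. In the three cases, $(r,s_1,s_2)$ equals $(1,1,0)$, $(0,0,1)$ and $(1,2,0)$. So $\alpha(1/2)$ equals $2/3$, $1/2$ and $5/6$, respectively. Choose $t=\tau^2>1/2$ with $\alpha(t)<1$. Now apply Proposition \ref{Psmall} with $\eta=2t-1$, and then Lemma \ref{Lgs}.

\emph{To (ii):} Let $\pi$ be based at the tangential base point at $0$, and identify it with the group based at $x$ by means of the path $p_x$. Then $\sigma$ acts on the latter group by
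$$\gamma\mapsto f_x(\sigma)\,\sigma(\gamma)\,f_x(\sigma)^{-1}.$$
An element $\sigma$ of an inertia group at $p$ or $p'$ acts trivially on $\pi$. So it acts on the group based at $x$ as conjugation by $f_x(\sigma)$.

The image of $f_x(\sigma)$ in $\pi^{\mathrm{ab}}\cong\Z_\ell(1)^2$ is given by the action of $\sigma$ on the $\ell$-power roots of $x$ and of $1-x$. Since $1-x$ is a unit at $p$ and $x$ is a unit at $p'$, our hypothesis shows that these images generate $\pi^{\mathrm{ab}}$. So the elements $f_x(\sigma)$ generate $\pi$, and the image of $G_{\Q}$ contains all inner automorphisms.

The image of $G_K$ then contains the conjugations by an open subgroup of $\pi$. This subgroup maps to the center of $\Pi_K(T,\{x\})$. Hence $\Pi_K(T,\{x\})$ is virtually abelian, and it is finite by Theorem \ref{Tkl}.
\end{proof}

For $x=6/41$ we have $1-x=35/41$, so part (ii) applies for every $\ell$.

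\section{Counting three-point covers over a fixed field}\label{Acount}

For a finitely generated pro-$\ell$ group $Q$, let $(D_m)$ be the Zassenhaus filtration, and put $\delta_m(Q)=\dim_{\F_\ell}D_m/D_{m+1}$. For the free pro-$\ell$ group of rank two, $\delta_m^{1/m}$ tends to $2$.

\begin{prop}\label{Pcount}
Let $1<\lambda<2$. There is a number field $K$, unramified outside $\ell$ and $\infty$, such that $Q=\Pi_K(T,B_T)$ satisfies
$$\limsup_m\delta_m(Q)^{1/m}\geq\lambda.$$
Moreover, there is $c>0$ such that, for infinitely many $N$, at least $N^{c\log N}$ geometrically distinct Galois three-point covers of degree at most $N$ are defined over $K$, together with all their automorphisms and ramification points.
\end{prop}

\begin{proof}
We may assume that $\lambda\geq4/3$. Put $t=\tau^2=1/\lambda$, and apply Corollary \ref{Ctripod}, Proposition \ref{Psmall} with $\eta=2t-1$, and Lemma \ref{Lgs}. If $I$ is the augmentation ideal of $\F_\ell[[Q]]$, we find that $\sum_m\dim(I^m/I^{m+1})t^m$ diverges. By Jennings's formula (\cite[Chapter 12]{DDMS}), this series equals $\prod_m[\ell]_{t^m}^{\delta_m}$. So $\sum_m\delta_mt^m$ diverges, which proves the first statement.

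Fix $\theta$ with $0<\theta<1-t$, and put $S_m=\delta_1+\cdots+\delta_m$. If $\delta_m<\theta S_m$ for all large $m$, then $S_m=O((1-\theta)^{-m})$, and $\sum_m\delta_mt^m$ converges. So $\delta_m\geq\theta S_m$ for infinitely many $m$.

For such an $m$, put $N=\ell^{S_m}=[Q:D_{m+1}]$. Every subgroup between $D_{m+1}$ and $D_m$ is normal in $Q$ and has index at most $N$. There are at least $\ell^{\lfloor\delta_m^2/4\rfloor}$ such subgroups, and they correspond to distinct open normal subgroups of $\pi$.
\end{proof}

\begin{remark}
Lubotzky (\cite{Lu}) showed that there are at most $N^{O(\log N)}$ two-generated groups of order at most $N$. The same bound therefore holds for the number of all Galois three-point covers of degree at most $N$ over $\CC$. So the count in Proposition \ref{Pcount} is optimal up to the value of $c$.
\end{remark}

\end{document}
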